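\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mfk}{\mathfrak{m}}
\newcommand{\nfk}{\mathfrak{n}}
\DeclareMathOperator{\Den}{Den}
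\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\mob}{mob}
\numberwithin{equation}{section}

\begin{document}

\title[Higher derivatives of Siegel--Eisenstein series]{Higher derivatives of Siegel--Eisenstein series of arbitrary level over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmetic Siegel--Weil formula for the central derivatives of all orders of Siegel--Eisenstein series of any degree over a global function field of odd characteristic. The quadratic space may be coherent or incoherent and arbitrarily ramified, and the Schwartz function is arbitrary. The formula covers the non-singular Fourier coefficients, and those of corank one whose complementary discriminant is not a square. In degree one it gives the whole Taylor expansion of every Fourier coefficient of every incoherent series.
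\end{abstract}

\maketitle

\section*{Introduction}

Kudla \cite{Kud} predicted that the central derivative of an incoherent Siegel--Eisenstein series on $\Sp_n$ is a generating series for degrees of special cycles. For $n=1$ over $\mathbb Q$ this is a theorem of Kudla, Rapoport and Yang \cite{KRY}. Over a global function field, Wei \cite[Theorem 0.1]{Wei} expressed the non-constant Fourier coefficients by cycles on a moduli scheme of Drinfeld modules. His theorem concerns $n=1$, the first derivative, and a distinguished Schwartz function. Feng, Yun and Zhang \cite{FYZ1} later found that, over function fields, derivatives of every order have a geometric meaning. They treat the non-singular coefficients of the spherical series on an everywhere unramified unitary group. In that setting, singular coefficients are treated in low rank in \cite{FYZ2,CH} and in corank one in \cite{FHM}. In this article we return to symplectic groups, and we allow arbitrary ramification and arbitrary level.

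Let $k$ be a global function field with constant field $\FF_q$, $q$ odd. Let $n\geq1$, and let $\Cc$ be a coherent or incoherent quadratic space of dimension $n+1$. Put $\gamma=1$ in the first case and $\gamma=-1$ in the second. Every Schwartz function on $\Cc(\AA)^n$ is a linear combination of the functions
$$\varphi_\mu=\mathbf 1_{\mu+\Lambda^n},\qquad \mu\in(\Lambda^\vee/\Lambda)^n,$$
for some integral lattice $\Lambda\subset\Cc(\AA)$. Let $\widetilde E^*_\beta(y,s,\varphi_\mu)$, for $\beta\in\Sym_n(k)$ and $y\in\GL_n(\AA)$, be the Fourier coefficients of the associated Eisenstein series, normalized by the explicit Euler product in \eqref{eq:norm}. We call $\beta$ \emph{admissible} if either $\det\beta\neq0$, or $\beta$ is equivalent to $\mathrm{diag}(\beta^\flat,0)$ with $\beta^\flat$ non-singular of size $n-1$ and $-\det\Cc/\det\beta^\flat$ not a square in $k$.

In Section \ref{sec:geo} we define a stack $\Sht^r_\Lambda$ of orthogonal shtukas whose $r$ legs move over the whole curve, including the bad places. For each integral lattice $\Lambda'\supset\Lambda$ and each admissible $\beta$, it carries a proper special $0$-cycle $\bz^r_{\Lambda'}(y,\beta,\mu)$. Write $\mob$ for the M\"obius function of the partially ordered set of lattices.

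\begin{thm}\label{thm:main}
{\rm (cf.\ Proposition \ref{prop:fourier} and Theorems \ref{thm:nonsing}, \ref{thm:corank})}
For all $\Cc,\Lambda,\mu,y$ and every admissible $\beta$, we have near $s=0$
\begin{multline*}
\widetilde E^*_\beta(y,s,\varphi_\mu)=\gamma^n\chi_\Cc(\det y)|\det y|^{\frac{n+1}2}\\
\cdot\sum_{\Lambda'}\frac{\mob(\Lambda'/\Lambda)}{[\Lambda':\Lambda]^{s}}\sum_{r\geq0}\frac{\deg\bz^r_{\Lambda'}(y,\beta,\mu)}{r!}\Big(\frac{s\ln q}2\Big)^r,
\end{multline*}
where $\Lambda'$ runs over the finitely many integral lattices containing $\Lambda$. In particular, if $\Lambda$ is a maximal integral lattice, then for every $r\geq0$
$$\frac{\partial^r}{\partial s^r}\widetilde E^*_\beta(y,s,\varphi_\mu)\Big|_{s=0}=\gamma^n\chi_\Cc(\det y)|\det y|^{\frac{n+1}2}\Big(\frac{\ln q}2\Big)^r\deg\bz^r_\Lambda(y,\beta,\mu).$$
\end{thm}

An incoherent binary space has non-trivial character. So for $n=1$ and $\gamma=-1$ every $\beta\in k$ is admissible, including $\beta=0$, and the theorem describes the entire Eisenstein series. The function $\varphi^{(\alpha)}$ of \cite{Wei} is the characteristic function of a maximal lattice. For this function and $r=1$, the left side of the second formula is the coefficient studied there, up to a non-zero constant. Shtukas now take the place of Drinfeld modules, and no multiplicity has to be assigned separately to a place at infinity.

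We prove nothing about the remaining singular coefficients. Their cycles are in general not proper, so a degree would first have to be defined by regularization.

The proof has three parts. First we embed $\Lambda$ in a unimodular lattice of larger rank. This device is familiar from integral models of Shimura varieties \cite{MP}, and Lemma \ref{lem:reduce} is a relative of the difference formula of Zhu \cite{Zhu}. For incoherent $\Cc$ the complementary lattice cannot exist over the whole curve, so we use it only near the bad places.

The second part is a local identity for unimodular lattices (Theorem \ref{thm:local}). Its first-order term is an equal characteristic analogue of the theorem of Li and Zhang \cite{LZ}. The use of a small map and a trace formula follows \cite{YZ,FYZ1}. Our small map turns out to be the family of Fano schemes of pencils of quadrics. Its smallness and its Fourier transform were studied over $\mathbb C$ by Chen, Vilonen and Xue \cite{CVX}.

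Finally we obtain the coefficients of corank one from the non-singular ones. Over number fields, Chen \cite{Che} does this by local limits. We use a global average instead.

Section \ref{sec:pre} fixes the notation, and Section \ref{sec:four} expresses the Fourier coefficients through local densities. The local identity is proved in Section \ref{sec:local}. Section \ref{sec:geo} constructs the cycles and treats non-singular $\beta$. Section \ref{sec:corank} treats corank one.

\section{Preliminary}\label{sec:pre}

\subsection{Basic setting}
Let $X$ be the smooth projective curve with function field $k$, let $g_k$ be its genus, and let $\AA$ be the adele ring. For a place $v$ we use the usual symbols $k_v,O_v,\pi_v,\FF_v,q_v$. Fix a non-trivial character $\psi_0$ of $\FF_q$ and a non-zero rational differential. Taking residues against this differential, followed by the trace, gives maps $\res_v:k_v\to\FF_q$. Put $\psi_v=\psi_0\circ\res_v$ and $\psi=\prod\psi_v$. Every non-trivial character of $k\backslash\AA$ has this form. Let $\Omega_v=\pi_v^{-\delta_v}O_v$ be the largest fractional ideal on which $\psi_v$ is trivial. These ideals form a line bundle $\Omega\subset k$ isomorphic to the canonical bundle. Haar measures are self-dual unless we say otherwise.

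We write quadratic forms as $(x,x)$ with $(\cdot,\cdot)$ symmetric bilinear. Dual lattices $M^\vee$ are taken with respect to $\Omega_v$. A lattice is \emph{integral} if its form takes values in $\Omega_v$, and \emph{unimodular} if $M=M^\vee$. The same words apply to vector bundles with a form. The Weil index $\gamma_v(V)$ of a non-degenerate space is the integral of $\psi_v((x,x))$ over any lattice containing its dual. For a global space, $\prod_v\gamma_v(V)=1$ by \cite{Weil}.

\subsection{Quadratic spaces and lattices}\label{sec:lat}
Let $\Cc=\{\Cc_v\}$ be a collection of non-degenerate quadratic spaces of dimension $n+1$, with a common determinant $\det\Cc\in k^\times/k^{\times2}$, which agrees with a global space at almost all places. Then $\gamma=\prod_v\gamma_v(\Cc_v)$ is $1$ if $\Cc$ is coherent and $-1$ if it is incoherent.

Fix an integral lattice $\Lambda=\prod\Lambda_v$, and let $S$ be the finite set of places where it is not unimodular. Choose an open set $U\subset X$ containing $S$, an integral bundle $N$ on $U$, and an anti-isometry $\iota:\Lambda^\vee/\Lambda\to N^\vee/N$. Such data exist: by weak approximation there is a diagonal form over $k$ which gives $-\Lambda_v$ for all $v\in S$, and we shrink $U$ so that it is unimodular on $U-S$. For $v\in S$, gluing $\Lambda_v$ and $N_v$ along $\iota$ gives a unimodular lattice $\Lambda_v^\sharp$. Through $\iota$, the integral lattices $\Lambda'\supset\Lambda$ correspond to the integral lattices $N'\supset N$.

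For an integral $O_v$-lattice $\Lambda_v$, let $\overline\Lambda_v$ be the quotient of $\Lambda_v/\pi_v\Lambda_v$ by its radical, and let $m_v$ be its dimension. Put $\epsilon_v=0$ if $m_v$ is odd. If $m_v$ is even, put $\epsilon_v=1$ or $-1$ according as $\overline\Lambda_v$ is split or not. Define
$$\rho(\Lambda_v,s)=(1+\epsilon_vq_v^{-s-m_v/2})\prod_{1\leq i\leq m_v/2}(1-q_v^{-2s-2i})^{-1}.$$

\subsection{Siegel--Eisenstein series}
Let $\mfk(y)$ and $\nfk(b)$ be the usual Levi and unipotent elements of the Siegel parabolic $P_n\subset\Sp_n$. Let $w_e$ be the Weyl element acting on the first $e$ coordinates. The Weil representation $\omega$ on Schwartz functions on $\Cc(\AA)^n$ satisfies
$$\omega(\nfk(b)\mfk(y))\varphi(x)=\chi_\Cc(\det y)|\det y|^{\frac{n+1}2}\psi(\tr b(x,x))\,\varphi(xy),$$
and $\omega(w_e)$ is $\gamma^e$ times the Fourier transform in the first $e$ variables. For even $n$ one works on the metaplectic cover, and $\chi_\Cc(\det y)$ stands for the root of unity in this formula for a chosen lift of $\mfk(y)$.

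Write $|a(g)|=|\det y|$ for $g\in\nfk(b)\mfk(y)\prod_v\Sp_n(O_v)$. Put
$$\Phi_\varphi(g,s)=|a(g)|^s(\omega(g)\varphi)(0),\qquad E(g,s,\varphi)=\sum_{h\in P_n(k)\backslash\Sp_n(k)}\Phi_\varphi(hg,s),$$
and
\begin{equation}\label{eq:norm}
\widetilde E(g,s,\varphi_\mu)=q^{n(g_k-1)(s+\frac{n+1}2)}\,[\Lambda^\vee:\Lambda]^{\frac{s+n}2}\prod_v\rho(\Lambda_v,s)\cdot E(g,s,\varphi_\mu).
\end{equation}
Then $\widetilde E^*_\beta(y,s,\varphi_\mu)$ is the mean of $\widetilde E(\nfk(b)\mfk(y),s,\varphi_\mu)\psi(-\tr b\beta)$ over $b\in\Sym_n(k)\backslash\Sym_n(\AA)$.

\section{Fourier coefficients and local densities}\label{sec:four}

\subsection{Local densities}
In this subsection all lattices are over $O_v$. For $b\in\Sym_e(k_v)$, let $\nu_v(b)$ be the length of $(bO_v^e+O_v^e)/O_v^e$. For an integral lattice $\Lambda$, an element $\mu\in(\Lambda^\vee/\Lambda)^e$ and $B\in\Sym_e(k_v)$, set
$$\alpha(\mu+\Lambda^e,B,s)=\int_{\Sym_e(k_v)}\int_{\mu+\Lambda^e}\psi_v\big(\tr b((x,x)-B)\big)\,q_v^{-s\nu_v(b)}\,dx\,db,$$
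where $\mu+\Lambda^e$ and $\Sym_e(O_v)$ are given volume one. This is a power series in $q_v^{-s}$, convergent for $\mathrm{Re}(s)\gg0$.

Let $H$ be the unimodular hyperbolic plane and $\Lambda_j=\Lambda\oplus H^j$. The mean of $\psi_v(\tr b(x,x))$ over $H^e$ is $q_v^{-\nu_v(b)}$. So, for large $j$, Fourier inversion shows that $\alpha(\mu+\Lambda^e,B,j)$ is the continuous density at $B$ of the Gram matrix of a random element of $\mu+\Lambda_j^e$. Here $\Sym_e(\Omega_v)$ has volume one. This interpolation is the one used in \cite{Kud}.

If $\Lambda$ is unimodular and $M$ is a lattice of rank $e$ with Gram matrix $B$, put
$$\Den(\Lambda,M,s)=\rho(\Lambda,s)\,\alpha(\Lambda^e,B,s).$$
It vanishes unless $M$ is integral. For integral $M$, the coefficient of $q_v^{-is}$ depends only on $B$ modulo $\pi_v^i\Omega_v$. If moreover $\Lambda$ has even rank $m$ and sign $\epsilon$, diagonalizing $b$ and evaluating the Gauss sums gives
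\begin{equation}\label{eq:gauss}
\alpha(\Lambda^e,B,s)=\sum_{b\in\Sym_e(k_v)/\Sym_e(O_v)}\psi_v(-\tr bB)\,(\epsilon q_v^{-s-m/2})^{\nu_v(b)}.
\end{equation}

\begin{lem}\label{lem:reduce}
Let $\Lambda^\sharp$ be the unimodular lattice obtained by gluing $\Lambda$, of rank $m$, and $N$ along an anti-isometry $\iota$. Let $M$ have basis $u_1,\dots,u_e$ and Gram matrix $B$. Take $\mu\in(\Lambda^\vee/\Lambda)^e$ and $\mu_0\in\Lambda^\vee/\Lambda$. Put $M^\sharp=N+\sum O_v(u_i+\iota\mu_i)$, and for $N'\supset N$ put $N''=N'+O_v\iota\mu_0$. Then
$$\sum_{N'\supset N}\frac{\mob(N'/N)}{[N'':N]^{2s+m-e-1}}\Den(\Lambda^\sharp,M^\sharp+N'',s)=\begin{cases}\rho(\Lambda,s)\,\alpha(\mu+\Lambda^e,B,s),&\mu_0=0,\\0,&\mu_0\neq0.\end{cases}$$
\end{lem}

\begin{proof}
We may take $s=j$ large and, by continuity, $B$ non-singular. Each density is then the volume of a set of isometric maps, for the fibre measure of the Gram map. A change of basis shows that the maps $x:M^\sharp\to\Lambda_j^\sharp$ which extend to $M^\sharp+N''$ have volume $[N'':N]^{-(2j+m-e-1)}$ times the density of $M^\sharp+N''$. By M\"obius inversion, the left side is $\rho(\Lambda^\sharp,j)$ times the volume of those $x$ for which $x(N)$ is a direct summand and $x(\iota\mu_0)\in\Lambda_j^\sharp$. There are none if $\mu_0\neq0$.

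Let $\mu_0=0$, and write $\sigma(\Lambda)=\#\SO(\overline\Lambda)(\FF_v)/q_v^{\dim\SO(\overline\Lambda)}$. By Witt's theorem and Hensel's lemma, the possible restrictions $x|_N$ form one orbit of $\mathrm O(\Lambda_j^\sharp)$. Modulo $\pi_v$, the stabilizer is an extension of $\mathrm O(\overline\Lambda_j)$ by a connected unipotent group. So the orbit has volume $\sigma(\Lambda_j^\sharp)/\sigma(\Lambda_j)$.

When $x|_N$ is the inclusion, extending it means choosing $x(u_i)\in\mu_i+\Lambda_j$ with Gram matrix $B$. These cosets get volume one, because $\Lambda_j^\sharp\to N^\vee$ is surjective with kernel $\Lambda_j$. The extensions therefore have volume $\alpha(\mu+\Lambda^e,B,j)$. Finally, the formulas for the orders of finite orthogonal groups show that $\rho(\Lambda,j)\sigma(\Lambda_j)=\prod_{i=1}^j(1-q_v^{-2i})$ for every $\Lambda$. The lemma follows.
\end{proof}

In particular, $\Den(\Lambda,M,s)$ does not change when the same unimodular lattice is added to $\Lambda$ and to $M$. Thus for unimodular $M$ it equals $1$ if $\rk\Lambda-\rk M=1$. If the difference of ranks is $2$, it equals $(1-\epsilon q_v^{-s-1})^{-1}$, where $\epsilon$ is the sign of the complement.

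\subsection{Frames}
\begin{defn}
A \emph{frame} $\bE$ of rank $e$ consists of an $e$-dimensional quadratic space $\Ec_k$ over $k$, possibly degenerate, a bundle $\Ec$ on $X-S$ with generic fibre $\Ec_k$, and a bundle $\Ec^\sharp\supset N$ on $U$ which equals $N\oplus\Ec$ over $U-S$. It is \emph{integral} if $\Ec$ and $\Ec^\sharp$ are.
\end{defn}

The line bundles $\det\Ec$ and $\det\Ec^\sharp\otimes(\det N)^{-1}$ glue to a line bundle $\det\bE$ on $X$. Put
\begin{align*}
d(\bE)&=e(2g_k-2)-2\deg\det\bE+\dim_{\FF_q}\Lambda^\vee/\Lambda,\\
\Den(\bE,s)&=\prod_{v\notin S}\Den(\Lambda_v,\Ec_v,s)\prod_{v\in S}\Den(\Lambda_v^\sharp,\Ec_v^\sharp,s).
\end{align*}
If $\bE$ is integral and non-degenerate, the discriminant modules of $\Ec$ and $\Ec^\sharp$ glue to a torsion sheaf $\bE^\vee/\bE$ of dimension $d(\bE)$ over $\FF_q$.

If $\bE$ has rank $n$ and corank one, its radical is a line bundle $R$ on $X$, and $\bM=\bE/R$ is a non-degenerate frame of rank $n-1$. We then put $\kappa=\kappa(\bM)=g_k-1+d(\bM)/2$, so that $d(\bE)=2(\kappa-\deg R)$. For frames of rank $n$ define
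$$\Wc(\bE,s)=q^{d(\bE)s/2}\Den(\bE,s)+\begin{cases}0,&\text{$\bE$ non-degenerate,}\\ \gamma\,q^{s\deg R+\kappa(s+1)}\Den(\bM,s),&\text{$\bE$ of corank one.}\end{cases}$$

To $(y,\beta,\mu)$ and an integral $\Lambda'\supset\Lambda$ we attach a frame $\bE_{\Lambda'}=\bE_{\Lambda'}(y,\beta,\mu)$. Its generic fibre is $(k^n,\beta)$. If $u_1,\dots,u_n$ are the columns of $y_v$, then $\Ec_v=\sum O_vu_i$ for $v\notin S$, and $\Ec_v^\sharp=N_v'+\sum O_v(u_i+\iota\mu_i)$ for $v\in S$.

\begin{prop}\label{prop:fourier}
Let $\rk\beta\geq n-1$, and put $c(y)=\gamma^n\chi_\Cc(\det y)|\det y|^{(n+1)/2}$. For $\mathrm{Re}(s)\gg0$,
$$\widetilde E_\beta^*(y,s,\varphi_\mu)=c(y)\sum_{\Lambda'}\mob(\Lambda'/\Lambda)[\Lambda':\Lambda]^{-s}\,\Wc(\bE_{\Lambda'},s).$$
\end{prop}

\begin{proof}
We may change $(y,\beta)$ by $\GL_n(k)$ and $(y,\mu)$ by $\prod_v\GL_n(O_v)$. So in corank one we may assume
$$\beta=\begin{pmatrix}\beta^\flat&0\\0&0\end{pmatrix},\qquad y=\begin{pmatrix}y^\flat&0\\ *&y_n\end{pmatrix},\qquad\mu=(\mu^\flat,\mu_n).$$
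Let $T_e$ be the factor in \eqref{eq:norm} times
$$\int_{\Sym_e(\AA)}\Phi_{\varphi_\mu}(w_e\nfk(b)\mfk(y),s)\,\psi(-\tr b\beta)\,db,$$
with $\Sym_e$ placed in the upper left corner. Unfolding along the Bruhat decomposition gives $\widetilde E^*_\beta=T_n$ for non-singular $\beta$, and $\widetilde E^*_\beta=T_n+T_{n-1}$ in corank one.

We have $|a(w_e\nfk(b))|=\prod_vq_v^{-\nu_v(b)}$. The self-dual volumes of $\Lambda$ and $\prod_vO_v$ are $[\Lambda^\vee:\Lambda]^{-1/2}$ and $q^{1-g_k}$. Moving $\mfk(y)$ to the left, we obtain
\begin{align*}
T_n&=c(y)\,q^{d(\bE_\Lambda)s/2}\prod_v\rho(\Lambda_v,s)\,\alpha(\mu+\Lambda_v^n,{}^ty\beta y,s),\\
T_{n-1}&=\gamma c(y)\,\mathbf 1_{\mu_n=0}\,|y_n|^sq^{\kappa_0(s+1)}\prod_v\rho(\Lambda_v,s)\,\alpha(\mu^\flat+\Lambda_v^{n-1},{}^ty^\flat\beta^\flat y^\flat,s).
\end{align*}
Here $\kappa_0=\kappa(\bM_0)$ for the frame $\bM_0=\bE_\Lambda(y^\flat,\beta^\flat,\mu^\flat)$ of rank $n-1$.

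Apply Lemma \ref{lem:reduce} to $T_n$ with $e=n$ and $\mu_0=0$. Since $q^{d(\bE_{\Lambda'})/2}=q^{d(\bE_\Lambda)/2}/[N':N]$, this gives the first term of $\Wc$. Apply it to $T_{n-1}$ with $e=n-1$ and $\mu_0=\mu_n$. The radical of $\bE_{\Lambda'}$ satisfies $q^{\deg R}=|y_n|/[N'':N']$, and the quotient is $\bM_0+N''$, for which $q^\kappa=q^{\kappa_0}/[N'':N]$. This gives the second term.
\end{proof}

\section{Special case: unimodular lattices}\label{sec:local}

\subsection{Chains of Lagrangians}
Let $P$ be a torsion sheaf on a smooth curve $C$ over $\FF_q$, with a perfect symmetric pairing into rational differentials modulo regular ones. Suppose $\dim_{\FF_q}P=2d$. The sum of the residues makes $P$ a non-degenerate quadratic space over $\FF_q$. A \emph{Lagrangian} over a scheme $T$ is an isotropic subbundle $L\subset P\otimes\mathcal O_T$ of rank $d$ which is stable under $\mathcal O_C$. Two Lagrangians are \emph{adjacent} if they contain a common subbundle of rank $d-1$ and differ in every fibre.

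Let $Z^r(P)$ be the projective scheme of chains $(L_0,\dots,L_r)$ with consecutive terms adjacent and $L_r=\Fr^*L_0$. Here $\Fr$ is the $q$-Frobenius of $T$. It carries the line bundles $\lambda_i=L_i/(L_{i-1}\cap L_i)$. Recall Fulton's class $c_F(Z)=c(T_Y)\cap s(Z,Y)$, which does not depend on the closed embedding of $Z$ in a smooth scheme $Y$ \cite[Example 4.2.6]{Ful}. Put
$$\Int_r(P)=\int_{Z^r(P)}\prod_{i=1}^r\frac{1+2c_1(\lambda_i)}{1+c_1(\lambda_i)}\cap c_F(Z^r(P)),\qquad\Int(P,s)=\sum_{r\geq0}\frac{\Int_r(P)}{r!}\Big(\frac{s\ln q}2\Big)^r.$$
We shall see that $\Int_r(P)$ is the degree of a virtual fundamental class.

If $P_1$ and $P_2$ have disjoint supports, each step of a chain in $P_1\oplus P_2$ takes place in one summand. So $Z^r(P_1\oplus P_2)$ is the disjoint union, over $i$, of $\binom ri$ copies of $Z^i(P_1)\times Z^{r-i}(P_2)$. Segre classes are multiplicative, and hence
\begin{equation}\label{eq:mult}
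\Int(P_1\oplus P_2,s)=\Int(P_1,s)\Int(P_2,s).
\end{equation}

In this section $\Lambda$ denotes a unimodular $O_v$-lattice. For a non-degenerate integral lattice $M$ of rank $\rk\Lambda-1$, put $M_0=\det M\otimes(\det\Lambda)^{-1}\otimes\Omega_v$. This is an integral lattice of rank one, and its discriminant module has the same length as that of $M$. Set $P(\Lambda,M)=M^\vee/M\oplus M_0^\vee/M_0$.

\begin{thm}\label{thm:local}
$\Den(\Lambda,M,s)$ is a polynomial in $q_v^{-s}$, and
$$\Int(P(\Lambda,M),s)=[M^\vee:M]^{s/2}\Den(\Lambda,M,s).$$
\end{thm}

We first check the case where $M^\vee/M$ has length one. Then $P$ is a plane over $\FF_v$, with sign $\epsilon$ say. Removing a unimodular summand, we may assume that $\Lambda$ is binary, and it then has sign $\epsilon$ as well. Formula \eqref{eq:gauss} gives $\Den=1+\epsilon q_v^{-s}$.

Over $\overline\FF_q$, a Lagrangian is a choice of an isotropic line in each of $\deg v$ planes. The scheme $Z^r(P)$ is finite \'etale, of degree $\tr(\Theta^r\Fr)$, where $\Theta$ is the adjacency operator on functions on this cube. The characters of the cube are eigenvectors of $\Theta$. Frobenius permutes the planes cyclically, so only the trivial character and the product of all signs contribute to the trace. We get $\Int(P,s)=q_v^{s/2}+\epsilon q_v^{-s/2}$, as required. The general case is proved in Section \ref{sec:endlocal}.

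\subsection{Modifications}\label{sec:mod}
Let $\Vc$ be a unimodular bundle of rank $e+1$ on $C\times T$. Fix a line bundle $\Delta$ on $C$ with $\Delta^2\cong\Omega^{e+1}$. An \emph{orientation} of $\Vc$ is an isometry $\det\Vc\cong\Delta$. An orientation given outside a relative divisor extends uniquely. Indeed it is locally a square root of a unit, so it extends on fibres by normality, and over thickenings because $2$ is invertible.

Take $x\in C(T)$ and an isotropic line subbundle $\ell\subset x^*\Vc$. Let $\Vc^\flat\subset\Vc$ consist of the sections whose value along $x$ lies in $\ell^\perp$. Then $(\Vc^\flat)^\vee/\Vc^\flat$ is a hyperbolic plane over $T$. One isotropic line is $\lambda=\Vc/\Vc^\flat\cong\ell^{-1}\otimes x^*\Omega$. The other is $\Vc'/\Vc^\flat\cong\lambda^{-1}$ for a unimodular bundle $\Vc'$, the \emph{modification of $\Vc$ along $(x,\ell)$}. It inherits any orientation of $\Vc$. A map $\Ec\to\Vc$ factors through $\Vc^\flat$ exactly when $x^*\Ec\to\lambda$ vanishes, and we then write $\ell\perp\Ec$. The class in $K$-theory of the parameters $(x,\ell)$, minus that of these equations, is
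\begin{equation}\label{eq:tau}
\tau=x^*T_C+\Hom(\ell,\ell^\perp/\ell)-\Hom(x^*\Ec,\lambda).
\end{equation}

\begin{lem}\label{lem:dict}
Let $\Ec$ be an integral bundle of rank $e$ on $C\times T$ whose degeneracy locus is finite over $T$. Put $\Ec_0=\det\Ec\otimes\Delta^{-1}\otimes\Omega$.
\begin{itemize}
\item[(1)] Oriented unimodular bundles $\Vc$ of rank $e+1$ with an isometric map $\Ec\to\Vc$ are equivalent to Lagrangians $L$ in the discriminant module of $\Ec\oplus\Ec_0$.
\item[(2)] The modifications of $\Vc$ with $\ell\perp\Ec$ correspond to the Lagrangians $L'$ adjacent to $L$, and $\lambda=L/(L\cap L')$.
\item[(3)] If $\Ec$ is pulled back from $C$ and $\ell\perp\Ec$, then $\tau=\lambda-\lambda^2$ on $(T_{\overline\FF_q})_{\rm red}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The cross product $u\mapsto u^\times$, defined by $(u^\times,w)=u\wedge w$ for $u\in\det\Ec$, is an isometric map $\Ec_0\to\Vc$ orthogonal to $\Ec$. Put $L=\Vc/(\Ec\oplus\Ec_0)$. Conversely, the inverse image of $L$ in $(\Ec\oplus\Ec_0)^\vee$ is a unimodular bundle. Outside the degeneracy locus it has a unique orientation whose cross product is the inclusion of $\Ec_0$, and this orientation extends.

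(2) A modification containing $\Ec$ has the same cross product as $\Vc$, so it gives an adjacent Lagrangian. Conversely, let $L'$ be adjacent to $L$ and put $\Vc^\flat=\Vc\cap\Vc'$. The ring $\mathcal O_C$ acts on the dual line bundles $\Vc/\Vc^\flat$ and $\Vc'/\Vc^\flat$ through one point $x\in C(T)$. Thus $\Vc^\flat$ is defined by a hyperplane $\ell^\perp\subset x^*\Vc$. The ideal of $x$ kills $(\Vc^\flat)^\vee/\Vc^\flat$, which says that $\ell$ is isotropic.

(3) The form on $\ell^\perp$ has rank $e-1$, so $x$ lies in the degeneracy locus. Hence $x$ is locally constant on $(T_{\overline\FF_q})_{\rm red}$, and bundles pulled back from $C$ by $x$ are trivial. Let $\pi$ be a uniformizer at $x$. Filtering $\Vc/\pi(\Ec\oplus\Ec_0)$ in two ways near $x$ shows that the class of $x^*\Vc$ is $e+1$. So $\tau=1+(e+1-\lambda-\lambda^{-1})\lambda-e\lambda=\lambda-\lambda^2$.
\end{proof}

\subsection{Pencils of quadrics}
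Now take $C=\operatorname{Spec}\FF_q[t]$, with $\Omega$ trivialized by $dt$. The sum of the residues on $C$ is the coefficient $[t^{-1}]$ in the expansion at infinity. Let $(W,J)$ be a non-degenerate quadratic space over $\FF_q$ of odd dimension $d=2l+1$, and let $W^+=W\oplus\langle-1\rangle$. Let $A$ be the affine space of symmetric forms $B$ on $W$. Put $\theta=J^{-1}B$ and $f=\det(t-\theta)$.

We give $\Ec=W[t]$ the form $tJ-B$, and take $\Lambda_v=W^+\otimes O_v$ and $\Delta=\det W^+[t]$. Then $\Ec_0=\langle-f\rangle$, and the discriminant module is
$$P_B=W\oplus\FF_q[t]/(f),\qquad\big((w,p),(w',p')\big)=J(w,w')-[t^{-1}](pp'/f),$$
where $t$ acts on $W$ by $\theta$. Let $\pi:Y\to A$ be the projective family of Lagrangians in $P_B$. Let $\Hc\subset Y\times_AY$ be the closed subscheme of adjacent pairs.

Let $A^\circ\subset A$ be the open set where $f$ is separable. Over it $P_B$ is geometrically a sum of $d$ planes. So $\pi$ is finite \'etale there, with fibre $\{\pm1\}^d$, and adjacency means changing one sign.

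Let $G$ be the variety of maximal isotropic subspaces $\tilde I\subset W^+$. The intersection $I=\tilde I\cap W$ has dimension $l$. Geometrically, $\tilde I\mapsto I$ identifies each of the two components of $G$ with the variety of isotropic $l$-planes in $W$, which has dimension $l(l+1)/2$.

\begin{lem}\label{lem:fano}
$Y$ is isomorphic over $A$ to the vector bundle $\{(B,\tilde I):B|_I=0\}$ on $G$. In particular, it is smooth of dimension $\dim A$.
\end{lem}

\begin{proof}
Let $\Pi_j$ be the space of polynomials of degree $<j$. In $P_B$ the subspace $\Pi_l$ is isotropic, $\Pi_l^\perp=W\oplus\Pi_{l+1}$, and $\Pi_l^\perp/\Pi_l=W^+$. Over a field, a Lagrangian $L$ meets the second summand of $P_B$ in an isotropic ideal $(h)$, where $h\mid f\mid h^2$. Then $\deg h>l$, so $L\cap\Pi_l=0$. It follows that, over any base, $L_1=L\cap\Pi_l^\perp$ is a subbundle which maps isomorphically onto a point $\tilde I$ of $G$. Elements $u,u'\in I$ lift to $(u,p),(u',p')\in L$ with $p,p'\in\Pi_l$. Pairing $t(u,p)$ with $(u',p')$ gives $B(u,u')=0$. This defines the morphism.

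We show that it is a monomorphism. Locally $\tilde I$ is spanned by vectors $(w,1)$. Such a vector lifts to $(w,p)\in L_1$ with $p$ monic of degree $l$. The lift is orthogonal to all $t^j(w,p)$, so
$$p^2=f\cdot J\big((t-\theta)^{-1}w,w\big).$$
A monic polynomial is determined by its square, so $\tilde I$ determines $L_1$. The vectors $t^j(w,p)$, $1\leq j\leq l$, map to a basis of $P_B/\Pi_l^\perp$. Hence they span $L$ together with $L_1$.

Being proper, the morphism is a closed immersion. Its target is smooth of dimension $\dim A$, with two geometric components. Since $Y$ dominates $A$, it contains one of them. The automorphism $(w,p)\mapsto(w,-p)$ shows that it contains both.
\end{proof}

\begin{lem}\label{lem:small}
{\rm(1)} We have $\dim Y\times_AY=\dim A$, and the part over $A-A^\circ$ has smaller dimension.

{\rm(2)} $\Hc$ is smooth of dimension $\dim A$, and $T_\Hc-\mathrm{pr}_2^*T_Y=\tau$ in $K$-theory.
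\end{lem}

\begin{proof}
(1) We work geometrically, on one component $\{(B,I)\}$ of $Y$. The pairs $(I,I')$ with $\dim I\cap I'=j$ form an orbit of $\SO(W)$ of codimension $j(j+1)/2$. Vanishing on $I$ and on $I'$ imposes $l(l+1)-j(j+1)/2$ linear conditions on $B$. So the fibre square is a union of $l+1$ irreducible pieces of dimension $\dim A$.

Over $A^\circ$ the fibre of the component is $\{\pm1\}^d/\{\pm1\}$. If two sign vectors differ in $i$ places, then $\min(i,d-i)$ is a locally constant function on the fibre square, and it takes $l+1$ values. Hence all $l+1$ pieces meet the inverse image of $A^\circ$.

(2) We verify the lifting criterion for a small extension of artinian local rings, with kernel $\mathfrak a$. By Lemma \ref{lem:dict}, a point of $\Hc$ consists of $B$, $\Vc$, $(x,\ell)$ and an isometric map $W[t]\to\Vc^\flat$. The bundle $\Vc$ is free. We can lift in turn $\Vc$ with its form and orientation, the pair $(x,\ell)$, and the linear map.

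The form induced on $W[t]$ is then $tJ-B'+\sum_{j\geq1}C_jt^j$, with $B'$ lifting $B$ and the $C_j$ having entries in $\mathfrak a$. Composing the map with $1-\frac12J^{-1}C_jt^{j-1}$ removes the top term $C_jt^j$ and changes only the term of degree $j-1$. Repeating this makes all $C_j$ zero. So $\Hc$ is smooth.

The pairs $(x,\ell)$ form a smooth scheme of relative dimension $d$ over $Y$, in which $\Hc$ is the zero scheme of a section of the rank $d$ bundle $\Hom(x^*\Ec,\lambda)$. By (1) it has codimension exactly $d$. This bundle is therefore its normal bundle.
\end{proof}

Let $K=R\pi_*\overline{\mathbb Q}_\ell$, for a prime $\ell\nmid q$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. By Lemmas \ref{lem:fano} and \ref{lem:small}(1), the map $\pi$ is small and $K[\dim A]$ is the intermediate extension of its restriction to $A^\circ$. Thus endomorphisms of $K|_{A^\circ}$ extend uniquely to $K$. The adjacency operator $\Theta$ on $K|_{A^\circ}$ is semisimple with eigenvalues $d-2i$, $0\leq i\leq d$. Let $K=\bigoplus K_i$ be the resulting decomposition. For $B\in A(\FF_q)$ write $K_i(B)$ for the trace of Frobenius on the stalk, and put $K_i(B)=0$ for $i>d$.

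\begin{prop}\label{prop:trace}
$\Int(P_B,s)=q^{ds/2}\sum_iK_i(B)q^{-is}$.
\end{prop}

\begin{proof}
We must show that $\Int_r(P_B)=\sum(d-2i)^rK_i(B)$. For $r=0$ this is the Grothendieck--Lefschetz formula. For $r\geq1$, let $\Gamma\subset Y^{2r}$ be the smooth subscheme of points
$$(L_0,L_1;\,L_1,L_2;\,\dots;\,L_{r-1},\Fr L_0).$$
Then $\Gamma\cap\Hc^r$ is the disjoint union of the $Z^r(P_B)$ for $B\in A(\FF_q)$. Since $\Gamma$ is a graph, its normal bundle $N_\Gamma$ is the sum of the $r$ bundles $\mathrm{pr}_2^*T_Y$. By \cite[Proposition 6.1]{Ful} and Lemma \ref{lem:small}(2), the part of $\Gamma\cdot\Hc^r$ on $Z=Z^r(P_B)$ is
$$\{c(N_\Gamma)\cap s(Z,\Hc^r)\}_0=\Big\{\prod_ic(\tau_i)^{-1}\cap c_F(Z)\Big\}_0.$$
By Lemma \ref{lem:dict}(3), its degree is $\Int_r(P_B)$.

We can also intersect first with the $r-1$ diagonals. This gives a cycle class $\zeta$ of dimension $\dim Y$ on $\Hc\times_Y\dots\times_Y\Hc$, which remains to be intersected with the graph of Frobenius. The trace formula \cite[Proposition A.12]{YZ} applies to any such class on a proper correspondence over $A$, when $Y$ is smooth and $\pi$ is proper. It says that the degree of the part over $B$ is the trace of $\zeta\circ\Fr$ on the stalk of $K$ at $B$. Over $A^\circ$ the class $\zeta$ acts as $\Theta^r$, so it acts on $K_i$ by $(d-2i)^r$.
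\end{proof}

\subsection{A finite Fourier transform}
Define functions $D_i$ on $A(\FF_q)$ by
$$\prod_{v\in C}\Den(\Lambda_v,\Ec_v,s)=\sum_{i\geq0}D_i(B)q^{-is}.$$
The dual space of $A$ is $\Sym^2W$. For $0\leq j\leq l$, let $\mathbb O_j\subset\Sym^2W$ be the variety of tensors of rank $j$ with isotropic image. It is geometrically connected, because $d$ is odd. Let $\Rc$ be the span of the $l+1$ functions $B\mapsto\sum_{\xi\in\mathbb O_j(\FF_q)}\psi_0(\tr\xi B)$.

\begin{lem}\label{lem:span}
The functions $K_i$ and $D_i$ lie in $\Rc$.
\end{lem}

\begin{proof}
The Fourier--Deligne transform commutes with proper direct image along the base, and exchanges the constant sheaves on a subbundle and on its annihilator, up to shift and twist \cite[\S1.2]{Lau}. By Lemma \ref{lem:fano} it takes $K$ to the direct image of the constant sheaf under
$$\{(\xi,\tilde I):\xi\in\Sym^2I\}\longrightarrow\Sym^2W$$
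(compare \cite[\S3.1]{CVX}). The image of this map is $\bigcup\mathbb O_j$. Over $\mathbb O_j$ it is smooth and proper, and its fibres are unions of Schubert cells of $G$. So $H^*(G)$ surjects onto the cohomology of the fibres, and the cohomology sheaves are geometrically constant on $\mathbb O_j$. The same then holds for every direct summand. Hence the Fourier transform of the function $K_i$ is constant on each $\mathbb O_j(\FF_q)$ and zero elsewhere.

We turn to $D_i$. By partial fractions, $\bigoplus_{v\in C}\Sym_d(k_v)/\Sym_d(O_v)$ is the space of rational symmetric matrices $b=b_1t^{-1}+b_2t^{-2}+\cdots$ vanishing at infinity. Put $\nu(b)=\sum_v\nu_v(b)\deg v$. By \eqref{eq:gauss}, the $D_i$ are linear combinations of the functions $\sum_\xi G_\nu(\xi)\psi_0(\tr\xi B)$, where
$$G_\nu(\xi)=\sum_{b_1=\xi,\ \nu(b)=\nu}\psi_0(-\tr b_2J).$$
Choose a basis of $W$ in which $\xi=\mathrm{diag}(\xi_0,0)$ with $\xi_0$ invertible of size $j$. In blocks, put
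$$b=\begin{pmatrix}p&u\\{}^tu&w\end{pmatrix},\qquad b'=\begin{pmatrix}-\xi_0p^{-1}\xi_0&\xi_0p^{-1}u\\{}^tup^{-1}\xi_0&w-{}^tup^{-1}u\end{pmatrix}.$$
Here $p=\xi_0t^{-1}+p_2t^{-2}+\cdots$, and $u,w$ are $O(t^{-2})$. Hence $b'=\mathrm{diag}(-\xi_0t+p_2,0)+b''$, where $b''$ vanishes at infinity and its lower right block is $O(t^{-2})$. Solving for $p,u,w$ shows that $b\mapsto(p_2,b'')$ is a bijection onto all such pairs of symmetric matrices.

The sum of the $\nu_v\deg v$ over all places of $\mathbb P^1$ is the degree of the map from $\mathbb P^1$ to a Grassmannian given by the graph of the matrix. The graphs of $b$ and $b'$ differ by a constant linear automorphism. So $\nu(b)=j+\nu(b'')$. Moreover
$$\tr b_2J=\tr p_2J_{11}+2\tr(b_1'')_{12}J_{21}+\tr(b_2'')_{22}J_{22}.$$
The sum over $p_2$ vanishes unless $J_{11}=0$, that is, unless the image of $\xi$ is isotropic. The sum over $b''$ does not involve $\xi_0$. So $G_\nu(\xi)$ depends only on the image of $\xi$. It is invariant under $\mathrm O(W)$, and by Witt's theorem it is constant on $\mathbb O_j(\FF_q)$.
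\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:endlocal}
By \eqref{eq:mult}, the case of length one, and Proposition \ref{prop:trace}, we have $K_i=D_i$ on $A^\circ(\FF_q)$.

For $0\leq j\leq l$, let $f_j$ be a product of monic irreducible polynomials of degrees $j$ and $d-j$, the first factor being $1$ if $j=0$. As $d$ is odd, some scalar multiple of the form $[t^{-1}](pp'/f_j)$ on $\FF_q[t]/(f_j)$ is isometric to $J$. So $f_j$ is the characteristic polynomial of some $B_j\in A^\circ(\FF_q)$. The series $\sum D_i(B_j)z^i$ equals $1\pm z^d$ for $j=0$, and $(1\pm z^j)(1\pm z^{d-j})$ otherwise. Thus the matrix $(D_i(B_j))_{0\leq i,j\leq l}$ is invertible. Since $\dim\Rc\leq l+1$, an element of $\Rc$ is determined by its values at the $B_j$. By Lemma \ref{lem:span}, $K_i=D_i$ on all of $A(\FF_q)$. That is, for every $W$ and $B$,
\begin{equation}\label{eq:pencil}
\Int(P_B,s)=q^{ds/2}\prod_{v\in C}\Den(\Lambda_v,\Ec_v,s).
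\end{equation}

Now take any $(\Lambda,M)$. Trivialize $\Omega_v$, and identify $O_v$ with the completed local ring of a point $v'\in C$ of the same degree. Let $W_1=M^\vee/M$ with its residue form, and let $h_1$ be the characteristic polynomial of $t$ on it. Every invertible residue class modulo $v'$ contains monic irreducible polynomials of all large degrees \cite[Theorem 4.8]{Ros}. So there is one, $h_2$, such that $\langle-h_1h_2\rangle\cong M_0$ at $v'$ and $\deg h_1h_2$ is odd.

Take $W=W_1\oplus\FF_q[t]/(h_2)$, with the form $[t^{-1}](pp'/h_2)$ on the second summand, and let $\theta$ be multiplication by $t$. The lattices $\Ec_{v'}$ and $M$ have isometric discriminant modules. By the Jordan decomposition they differ only by unimodular summands. Since also $\Ec_{0,v'}\cong M_0$, the pairs $(\Lambda_{v'},\Ec_{v'})$ and $(\Lambda,M)$ have the same $P$ and the same $\Den$.

The only other place contributing to \eqref{eq:pencil} is $h_2$, where the length is one. Cancelling its factor gives the identity of the theorem. It shows that $\Den(\Lambda,M,s)$ is a polynomial divided by $1\pm q^{-s\deg h_2}$, the polynomial having degree at most $\deg h_1h_2$ in $q^{-s}$. By \eqref{eq:mult} and Proposition \ref{prop:trace} this polynomial is symmetric or antisymmetric about its middle degree, because $Z^r(P_B)$ is empty for one parity of $r$ (see the proof of Corollary \ref{cor:fe} below). For large $\deg h_2$, its coefficients in degrees $<\deg h_2$ are those of $\Den(\Lambda,M,s)$.

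It remains to exclude poles. The classical local density $\alpha$ of a non-degenerate lattice is a polynomial in $q_v^{-s}$: the Whittaker integral is entire (cf.\ \cite[Proposition 4.2]{Wei}), and it is rational by what we have just shown. For a direct argument, add a unimodular line if necessary to make $\rk\Lambda$ even. In \eqref{eq:gauss}, $\nu_v(b)$ is invariant under $\GL_e(O_v)$, and the orbit of the non-singular matrix $B$ under this group is open. Averaging over this orbit removes all $b$ outside a compact set. So $\alpha$ is a polynomial. As $\rho(\Lambda,s)$ has no pole on $\mathrm{Re}(s)=0$, neither has $\Den(\Lambda,M,s)$, and it is a polynomial. \qed

\begin{cor}\label{cor:fe}
Let $\varepsilon=\gamma_v((M\oplus M_0)\otimes k_v)$. Then $\varepsilon=\pm1$ and
$$\Den(\Lambda,M,s)=\varepsilon\,[M^\vee:M]^{-s}\Den(\Lambda,M,-s).$$
\end{cor}

\begin{proof}
The Weil index $\varepsilon$ is the normalized Gauss sum of the $\FF_q$-space $P$. So it is $1$ if $P$ is split and $-1$ otherwise. Adjacent Lagrangians lie in opposite families of maximal isotropic subspaces, and Frobenius preserves the two families exactly when $P$ is split. Hence $Z^r(P)$ is empty unless $(-1)^r=\varepsilon$.
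\end{proof}

For a non-degenerate integral frame $\bE$ of rank $n$, let $V$ be the global space of dimension $n+1$ and determinant $\det\Cc$ which contains $\Ec_k$. We have $\gamma_v(\Cc_v)=1$ for $v\notin S$, and $\gamma_v(\Cc_v)\gamma_v(N_v\otimes k_v)=1$ for $v\in S$. So the local signs of $\bE$ satisfy
\begin{equation}\label{eq:sign}
\varepsilon_v=\gamma_v(V)/\gamma_v(\Cc_v),\qquad\prod_v\varepsilon_v=\gamma.
\end{equation}

\section{Algebro-geometric aspects}\label{sec:geo}

\subsection{Shtukas and special cycles}
We return to the global data of Section \ref{sec:lat}. Let $\Delta$ be the line bundle on $X-S$ with generic fibre $\langle\det\Cc\rangle$ whose form gives $\Delta^2\cong\Omega^{n+1}$. Define $\Delta^\sharp$ on $U$ in the same way from $\det N\otimes\langle\det\Cc\rangle$. Orientations refer to these bundles.

\begin{defn}
Let $\bE$ be an integral frame of rank $e\leq n$. A point of $\Bun(\bE)$ over $T$ consists of:
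\begin{itemize}
\item[(i)] an oriented unimodular bundle $\Vc$ of rank $n+1$ on $(X-S)\times T$, with an isometric map $\Ec\to\Vc$;
\item[(ii)] an oriented unimodular bundle $\Vc^\sharp$ on $U\times T$, with an isometric map $\Ec^\sharp\to\Vc^\sharp$;
\item[(iii)] an identification $\Vc^\sharp=N\oplus\Vc$ over $U-S$, compatible with these structures.
\end{itemize}
Such a point can be modified along $(x,\ell)$, where $x\in X(T)$ and $\ell\perp\Ec$, respectively $\ell\perp\Ec^\sharp$. The two notions agree over $U-S$. The stack $\Zc^r(\bE)$ classifies chains $\Vc_0,\dots,\Vc_r$ in $\Bun(\bE)$ in which $\Vc_{i-1}$ is the modification of $\Vc_i$ along a given $(x_i,\ell_i)$, together with an isomorphism $\Vc_r\cong\Fr^*\Vc_0$ in $\Bun(\bE)$.
\end{defn}

We let $\Sht^r_\Lambda$ be the stack attached to the frame $(0,N)$ of rank zero. Every $\Zc^r(\bE)$ maps to it. For $S=\emptyset$, it is the usual stack of $\SO_{n+1}$-shtukas with $r$ minuscule legs. In general, consider the locus where the legs avoid $S$ and $N$ is a subbundle of $\Vc^\sharp$. There the complement of $N$ is a shtuka with discriminant module $\Lambda^\vee/\Lambda$, and $\Zc^r(\bE_\Lambda(y,\beta,\mu))$ classifies Frobenius-invariant $n$-tuples $x$ of rational sections with $(x,x)=\beta$ and $xy$ in the coset $\mu$.

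As in \cite[\S5]{FYZ2}, we read these definitions on derived schemes $T$. Thus $\Bun(\bE)$ is the derived stack of sections of a stack over $X$. That stack classifies oriented non-degenerate spaces with an isometric map from the fibre of $\Ec$, respectively $\Ec^\sharp$, the isometry equations being imposed in the derived sense.

Over $\Bun(\bE)$, the stack of pairs $(x,\ell)$ is locally the derived zero locus of a section of $\Hom(x^*\Ec,\lambda)$, or of $\Hom(x^*\Ec^\sharp,\lambda)$, on a smooth family of quadrics. So it is quasi-smooth, with relative tangent class \eqref{eq:tau}. Frobenius has zero differential. Hence the tangent complex of $\Zc^r(\bE)$ is the relative tangent complex of the map sending a chain to $\Vc_r$, which is an iterated extension of $r$ complexes of the above kind.

It follows that $\Zc^r(\bE)$ is a quasi-smooth Deligne--Mumford stack of virtual dimension $r(n-e)$. Let $[\Zc^r(\bE)]$ be its virtual fundamental class \cite{BF}. We define
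$$\bz^r_{\Lambda'}(y,\beta,\mu)=[\Zc^r(\bE_{\Lambda'}(y,\beta,\mu))],$$
regarded as a cycle over $\Sht^r_\Lambda$. It is zero if the frame is not integral.

\subsection{The non-singular coefficients}
\begin{thm}\label{thm:nonsing}
Let $\bE$ be a non-degenerate integral frame of rank $n$. Then the classical stack underlying $\Zc^r(\bE)$ is a projective scheme, and
\begin{equation}\label{eq:goal}
\sum_{r\geq0}\frac{\deg[\Zc^r(\bE)]}{r!}\Big(\frac{s\ln q}2\Big)^r=\Wc(\bE,s).
\end{equation}
\end{thm}

\begin{proof}
Put $P=\bigoplus_{v\notin S}P(\Lambda_v,\Ec_v)\oplus\bigoplus_{v\in S}P(\Lambda_v^\sharp,\Ec_v^\sharp)$. Apply Lemma \ref{lem:dict} on $X-S$ and on $U$. The two descriptions agree on $U-S$, where $N$ is unimodular. So the classical stack is $Z^r(P)$.

By Siebert's formula \cite[\S4]{Sie}, a perfect obstruction theory of virtual dimension zero on a projective scheme $Z$, with virtual tangent class $T^{\rm vir}$, has virtual class $\{c(T^{\rm vir})^{-1}\cap c_F(Z)\}_0$. Lemma \ref{lem:dict}(3) therefore gives $\deg[\Zc^r(\bE)]=\Int_r(P)$. Now apply \eqref{eq:mult} and Theorem \ref{thm:local}.
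\end{proof}

\begin{rem}
By \eqref{eq:sign}, $\varepsilon_v=-1$ exactly when $\Cc_v$ does not represent $\beta$. Every point of the cycle has a leg at each such place. This is the geometric reason for the lower bound on the order of vanishing in \cite[Proposition 4.6]{Wei}.
\end{rem}

\section{Fourier coefficients of corank one}\label{sec:corank}

In this section $\bM$ is a non-degenerate integral frame of rank $n-1$, with generic fibre $M_k$, such that $-\det\Cc/\det M_k$ is not a square. Let $k'/k$ be the corresponding quadratic extension and $\eta$ its character. Write $\kappa=\kappa(\bM)$.

\subsection{The analytic side}
\begin{lem}\label{lem:FE}
Let $\bE$ be a frame of corank one with $\bE/R=\bM$. Then $\Den(\bM,s)/L(s+1,\eta)$ and $\Den(\bE,s)/L(s,\eta)$ are polynomials in $q^{-s}$, and
$$q^{\kappa s}\Den(\bE,s)=q^{\kappa(1-s)}\Den(\bM,-s).$$
\end{lem}

\begin{proof}
Fix $v$. Let $(\Lambda,M)$ be the pair of lattices which defines the factor $A_v(s)$ of $\Den(\bM,s)$. The factor of $\Den(\bE,s)$ is $D_v(s)=\Den(\Lambda,M\oplus\langle0\rangle,s)$. Let $d_v$ be the length of $M^\vee/M$, and put $\kappa_v=(d_v+\delta_v)/2$. Then $\sum\kappa_v\deg v=\kappa$.

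Take $s=j$ large. To compute the density of $M\oplus\langle b\rangle$, first fix an isometric map $x:M\to\Lambda_j$. The last vector ranges over the complement $\Lambda_x$ of $x(M)$, with $q_v^{d_v/2}$ times the self-dual measure. By Fourier inversion in $b$, the density is
$$q_v^{\kappa_v}\int_x\int_{k_v}\Big(\int_{\Lambda_x}\psi_v(c(w,w))\,dw\Big)\psi_v(-bc)\,dc\,dx.$$
The discriminant module of $\Lambda_x$ has length at most $d_v$. So for $\ord_vc\leq-d_v$ the inner integral is $\gamma_v'\eta_v(c)|c|_v^{-1-s}$, where $\gamma_v'=\gamma_v(\Cc_v)/\gamma_v(M_k)$. For $0\neq b\in\pi_v^{d_v}\Omega_v$, subtracting the value at $b=0$ gives
\begin{equation}\label{eq:germ}
\Den(\Lambda,M\oplus\langle b\rangle,s)=D_v(s)+q_v^{\kappa_v}\gamma_v'\,\eta_v(-b)|b|_v^s\,\Gamma_v(-s)A_v(s).
\end{equation}
Here $\Gamma_v(s)$ is the continuation of $\int_{k_v}\eta_v(c)|c|_v^{s-1}(\psi_v(c)-1)\,dc$ from $\mathrm{Re}(s)<0$. This is Tate's local factor \cite{Tat}. It is a monomial in $q_v^{-s}$ times $L_v(s,\eta)/L_v(1-s,\eta)$, the monomial being $1$ for almost all $v$. For a large finite set $\Sigma$ of places, the global functional equation reads
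\begin{equation}\label{eq:tate}
L^\Sigma(s,\eta)\prod_{v\in\Sigma}\Gamma_v(s)=L^\Sigma(1-s,\eta).
\end{equation}

The left side of \eqref{eq:germ} is a polynomial. If $\eta_v$ is unramified, compare $b$ with $\pi_vb$. Otherwise compare $b$ with $ub$, for a unit $u$ with $\eta_v(u)=-1$. In both cases we find that $D_v(s)/L_v(s,\eta)$ and $A_v(s)/L_v(s+1,\eta)$ are polynomials.

Next fix $b\in k^\times$. Apply Corollary \ref{cor:fe} to $M\oplus\langle\pi_v^{2i}b\rangle$ for large $i$. Its sign $\varepsilon_v$ does not depend on $i$. Comparing the terms of \eqref{eq:germ} which are independent of $i$, we get
$$D_v(s)=\varepsilon_v\gamma_v'\eta_v(-b)\,q_v^{\kappa_v(1-2s)}\,\Gamma_v(s)A_v(-s).$$
For almost all $v$ we have $A_v(s)=L_v(s+1,\eta)$, and hence $D_v(s)=L_v(s,\eta)$. Moreover $\prod\varepsilon_v=\gamma$ by \eqref{eq:sign}, while $\prod\gamma_v'=\gamma$ and $\prod\eta_v(-b)=1$. Multiplying over $v\in\Sigma$ and using \eqref{eq:tate} completes the proof.
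\end{proof}

\subsection{Properness}
\begin{lem}\label{lem:proper}
The stack $\Zc^r(\bM)$ is proper over $\FF_q$. If $\bE$ has corank one and $\bE/R=\bM$, then $\Zc^r(\bE)$ has the same underlying classical stack, and
\begin{equation}\label{eq:excess}
[\Zc^r(\bE)]=\prod_{i=1}^rc_1(\lambda_i\otimes x_i^*R^{-1})\cap[\Zc^r(\bM)].
\end{equation}
\end{lem}

\begin{proof}
Take a geometric point of $\Zc^r(\bM)$. The orthogonal complements of $\bM$ in $\Vc_i$ and $\Vc_i^\sharp$ glue to an integral bundle $\Tc_i$ of rank two, whose discriminant has degree at most $d(\bM)$. It has isotropic lines only if $k'$ is the constant field extension. In that case the orientation labels the two isotropic line subbundles $\Tc_i^\pm$ by the square roots of $-\det\Cc/\det M_k$, and Frobenius exchanges the labels. A modification changes their degrees by at most one. Hence
$$|\deg\Tc_0^+-\deg\Tc_0^-|\leq r,\qquad\deg\Tc_0^++\deg\Tc_0^-\leq2g_k-2.$$
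A non-isotropic line subbundle has degree at most $g_k-1$. So in all cases $\Tc_0$ lies in a bounded family. The point of $\Bun(\bM)$ lies between $\bM\oplus\Tc_0$ and its dual. Therefore $\Zc^r(\bM)$ is of finite type.

We check the valuative criterion. Take a point over the fraction field of a discrete valuation ring $O$. The legs extend over $O$. Let $O'$ be the local ring of $X_O$ at the generic point of the special fibre. On a regular surface, bundles and their maps extend uniquely across closed points. The lines $\ell_i$ extend because quadrics are proper. So the extensions of our point correspond to the unimodular $O'$-lattices in the binary complement of $M_k$ which are equal to their Frobenius pull-back.

We may replace $O$ by finite extensions. If $k'$ is not constant, the binary space stays anisotropic over the completion of $O'$. After a ramified extension it has exactly one unimodular lattice. If $k'$ is constant, the unimodular lattices are $\varpi^jO'e_+\oplus\varpi^{-j}O'e_-$, where $e_\pm$ is a hyperbolic basis, $\varpi$ is a uniformizer of $O$, and $j\in\mathbb Q$. Frobenius acts by $j\mapsto c-qj$ for some $c\in\mathbb Q$, which has exactly one fixed point. This proves properness.

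At a geometric point of $\Zc^r(\bE)$, the image of $R$ is isotropic, orthogonal to $M_k$ and stable under Frobenius. By the first paragraph it is zero. Over any base, if the map from $R$ vanishes modulo an ideal $\mathfrak a$, then the relation $\Vc_r=\Fr^*\Vc_0$ shows that it vanishes modulo $\mathfrak a^q$. So it always vanishes, and $\Zc^r(\bM)\to\Zc^r(\bE)$ is an isomorphism of classical stacks.

By the description of the tangent complexes in Section \ref{sec:geo}, the cone of the tangent map is $\mathcal N[-1]$, where $\mathcal N$ is an iterated extension of the line bundles $\Hom(x_i^*R,\lambda_i)$. The two obstruction theories thus differ by the excess bundle $\mathcal N$, which gives \eqref{eq:excess}.
\end{proof}

The degree of the right side of \eqref{eq:excess} is a polynomial in $a=\deg R$. We denote it by $v_r(a)$.

\subsection{An average of special cycles}
Let $\Lc$ be a line bundle on $X$ of degree $-a<0$. Let $\Sc(\Lc)$ be the set of integral frames $\bE$ which are extensions of $\Lc$ by $\bM$, with a form extending that of $\bM$. Write the generic fibre as $M_k\oplus\langle b\rangle$. Then $\bE$ is given by a gluing map $\phi:\Lc\to\bM^\vee/\bM$ and by $b$, subject to the integrality of $b+(\phi,\phi)$. For each $\phi$, the possible $b$ form a torsor under $H^0(X,\Lc^{-2}\otimes\Omega)$. Therefore
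$$\#\Sc(\Lc)=q^{\kappa+h},\qquad h=2a+d(\bM)/2,$$
and $d(\bE)=2(\kappa+a)$ for all $\bE\in\Sc(\Lc)$.

\begin{lem}\label{lem:avg}
For large $a$ we have $\sum_{\bE\in\Sc(\Lc)}\deg[\Zc^r(\bE)]=(-1)^rq^h\,v_r(a)$.
\end{lem}

\begin{proof}
Over $\Bun(\bM)$, the quotients of $\Vc$ and $\Vc^\sharp$ by $\bM$ glue to a flat family $\Fc$ of coherent sheaves on $X$. They have rank two and degree $2g_k-2+d(\bM)/2$, so $\chi(\Lc^{-1}\otimes\Fc)=h$. On $\Zc^r(\bM)$ we obtain sheaves $\Fc_{i-1}\supset\Fc_i^\flat\subset\Fc_i$. Let $\Zc_\Lc\to\Zc^r(\bM)$ be the derived stack of maps $t_i:\Lc\to\Fc_i^\flat$ such that $t_i=t_{i+1}$ in $\Fc_i$ for $i<r$, and $t_r=\Fr^*t_1$ in $\Fc_r$.

By pull-back, a map $\Lc\to\Fc$ is the same as an extension $\bE$ of $\Lc$ by $\bM$ with a map to $(\Vc,\Vc^\sharp)$ extending that of $\bM$. This map induces a form on $\bE$. So $\Zc_\Lc$ maps to the derived Frobenius fixed locus of the stack of extensions with forms. As Frobenius has zero differential, this locus is the discrete set $\Sc(\Lc)$. The fibre over $\bE$ is $\Zc^r(\bE)$. Thus the sum in the lemma is $\deg[\Zc_\Lc]$.

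For large $a$, the complexes $G_i=R\Hom(\Lc,\Fc_i)$ and $G_i^\flat=R\Hom(\Lc,\Fc_i^\flat)$ are vector bundles on $\Zc^r(\bM)$, of ranks $h$ and $h-1$. If $r=0$ we are counting the $q^h$ rational maps $\Lc\to\Fc_0$, and the lemma follows. For $r\geq1$, the stack $\Zc_\Lc$ is the derived zero locus, on the total space of $\bigoplus G_i^\flat$, of the section
$$(ct_1-t_2,\ \dots,\ ct_{r-1}-t_r,\ ct_r-\Fr^*t_1)$$
of $\bigoplus_{i=1}^rG_i$, with $c=1$.

Let $c$ vary over the affine line. The zero locus is finite over the product of $\Zc^r(\bM)$ with this line. Indeed $t_2,\dots,t_r$ are linear in $t_1$, and the $q$-th powers of the coordinates of $t_1$ are linear in $t_1$. By Lemma \ref{lem:proper}, the degree is independent of $c$.

Take $c=0$. For $i\geq2$ the equation $t_i=0$ has excess bundle $G_{i-1}/G_i^\flat=\lambda_i^{-1}\otimes x_i^*\Lc^{-1}$. The equation $\Fr^*t_1=0$ cuts out the zero section with multiplicity $q^{h-1}$. Its excess bundle $\Fr^*(G_0/G_1^\flat)$ has Chern class $q\,c_1(G_0/G_1^\flat)$. So the degree is that of $q^h\prod_ic_1(\lambda_i^{-1}\otimes x_i^*\Lc^{-1})\cap[\Zc^r(\bM)]$, as claimed.
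\end{proof}

\subsection{Geometric interpretation of the coefficients of corank one}
\begin{thm}\label{thm:corank}
Formula \eqref{eq:goal} holds for every frame $\bE$ of corank one with $\bE/R=\bM$.
\end{thm}

\begin{proof}
For any frame, write $\Den(\cdot,s)=\sum_iD_i(\cdot)q^{-is}$. We claim that
\begin{equation}\label{eq:mean}
\sum_{\bE'\in\Sc(\Lc)}D_i(\bE')=q^{\kappa+h}D_i(\bM)\qquad\text{for }i<2a.
\end{equation}
Indeed, $D_i(\bE')$ is a sum, over the effective divisors $\mathfrak d$ of degree $i$, of products of local coefficients. Each product depends only on the local Gram matrices modulo $\mathfrak d$. As $H^1(X,\Lc^{-2}\otimes\Omega(-\mathfrak d))=0$, the last diagonal entry is equidistributed modulo $\mathfrak d$ for every $\phi$. So the global mean is the product of the local means over the last row of the Gram matrix. Integrating a density over the last row gives the density of the remaining block. This proves \eqref{eq:mean}.

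Fix $r$ and let $a\to\infty$. For non-degenerate $\bE'\in\Sc(\Lc)$, Corollary \ref{cor:fe} and \eqref{eq:sign} give $D_{2(\kappa+a)-i}(\bE')=\gamma D_i(\bE')$. By Theorem \ref{thm:nonsing},
$$\deg[\Zc^r(\bE')]=(1+(-1)^r\gamma)\sideset{}{'}\sum_{0\leq i\leq\kappa+a}(2\kappa+2a-2i)^rD_i(\bE'),$$
where the prime means that the last term is halved.

There are at most $q^{d(\bM)}$ degenerate frames in $\Sc(\Lc)$, namely those with $b=0$. Their non-degenerate quotients are integral frames containing $\bM$, so they lie in a fixed finite set. For these frames $\deg[\Zc^r(\bE')]=O(a^r)$ by Lemma \ref{lem:proper}, and $D_i(\bE')=O(q^i)$ by Lemma \ref{lem:FE}. So they contribute $o(q^h)$ to either side of the last formula. Summing it over $\Sc(\Lc)$, and using Lemma \ref{lem:avg} and \eqref{eq:mean}, we obtain
\begin{equation}\label{eq:asym}
v_r(a)=q^\kappa(\gamma+(-1)^r)\sideset{}{'}\sum_{0\leq i\leq\kappa+a}(2\kappa+2a-2i)^rD_i(\bM)+o(1).
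\end{equation}

Put $F(z)=\sum_iD_i(\bM)z^i$. By Lemma \ref{lem:FE}, $F(z)=F_0(z)+c/(1+z)$ with $F_0$ holomorphic for $|z|<q$. The constant $c$ can be non-zero only if $k'$ is the constant field extension. For $F_0$, the sum in \eqref{eq:asym} can be extended to all $i$ with error $o(1)$. For the polar part we use
$$\sideset{}{'}\sum_{0\leq i\leq j}(-1)^ie^{2(j-i)u}=\frac{e^{2ju}}{1+e^{-2u}}-\frac{(-1)^j}2\tanh u.$$
We find, for a constant $c_r$,
$$v_r(a)=q^\kappa(\gamma+(-1)^r)\frac{d^r}{du^r}\Big(e^{2(\kappa+a)u}F(e^{-2u})\Big)\Big|_{u=0}+c_r(-1)^a+o(1).$$
Both $v_r(a)$ and the first term on the right are polynomials in $a$. Hence they are equal for every integer $a$.

Take $a=\deg R$ and $u=\frac12s\ln q$, and sum over $r$. By Lemma \ref{lem:proper}, the left side of \eqref{eq:goal} equals
$$\gamma\,q^{as+\kappa(s+1)}\Den(\bM,s)+q^{-as+\kappa(1-s)}\Den(\bM,-s).$$
By Lemma \ref{lem:FE}, the second term is $q^{(\kappa-a)s}\Den(\bE,s)=q^{d(\bE)s/2}\Den(\bE,s)$. So the sum is $\Wc(\bE,s)$.
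\end{proof}

For admissible $\beta$, every integral frame $\bE_{\Lambda'}(y,\beta,\mu)$ is covered by Theorem \ref{thm:nonsing} or Theorem \ref{thm:corank}. Substituting \eqref{eq:goal} into Proposition \ref{prop:fourier}, and continuing analytically to $s=0$, proves Theorem \ref{thm:main}.

\begin{thebibliography}{FYZ2}

\bibitem[BF]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem[Che]{Che} R. C. Chen, \emph{Co-rank 1 arithmetic Siegel--Weil I: Local non-Archimedean}, arXiv:2405.01426.

\bibitem[CH]{CH} Y. Chen and B. Howard, \emph{Intersection formulas on moduli spaces of unitary shtukas}, arXiv:2311.08161.

\bibitem[CVX]{CVX} T.-H. Chen, K. Vilonen and T. Xue, \emph{Springer correspondence, hyperelliptic curves, and cohomology of Fano varieties}, arXiv:1510.05986.

\bibitem[FHM]{FHM} T. Feng, B. Howard and M. Mkrtchyan, \emph{Higher Siegel--Weil formula for unitary groups II: corank one terms}, preprint, 2025.

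\bibitem[FYZ1]{FYZ1} T. Feng, Z. Yun and W. Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. 235 (2024).

\bibitem[FYZ2]{FYZ2} T. Feng, Z. Yun and W. Zhang, \emph{Higher theta series for unitary groups over function fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 58 (2025).

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Kud]{Kud} S. Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. 146 (1997).

\bibitem[KRY]{KRY} S. Kudla, M. Rapoport and T. Yang, \emph{On the derivative of an Eisenstein series of weight one}, Int. Math. Res. Not. (1999).

\bibitem[Lau]{Lau} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[LZ]{LZ} C. Li and W. Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. 228 (2022).

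\bibitem[MP]{MP} K. Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016).

\bibitem[Ros]{Ros} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.

\bibitem[Sie]{Sie} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, arXiv:math/0509076.

\bibitem[Tat]{Tat} J. Tate, \emph{Fourier analysis in number fields and Hecke's zeta-functions}, in: Algebraic number theory, Academic Press, 1967.

\bibitem[Wei]{Wei} F.-T. Wei, \emph{On derivatives of Siegel-Eisenstein series over global function fields}, arXiv:1610.07065.

\bibitem[Weil]{Weil} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).

\bibitem[YZ]{YZ} Z. Yun and W. Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).

\bibitem[Zhu]{Zhu} B. Zhu, \emph{Arithmetic Siegel--Weil formula on $\mathcal X_0(N)$}, arXiv:2304.10696.

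\end{thebibliography}

\end{document}
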